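\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}
\title[Equilibrium states for ergodic toral automorphisms]{On uniqueness of equilibrium states for ergodic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Almost weak specification was introduced by Marcus to study ergodic automorphisms of the torus. Pavlov showed that in expansive systems it forces uniqueness of equilibrium states when the gaps are sublogarithmic, and that logarithmic gaps do not suffice. Non-hyperbolic toral automorphisms are not expansive, and they need logarithmic gaps to control a H\"older potential, so they have remained outside this theory.

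We prove that every H\"older potential on a totally irreducible ergodic toral automorphism has at most one ergodic equilibrium state of positive entropy, and that this state has the K-property. In particular, every H\"older suspension flow over such a map is intrinsically ergodic. For an arbitrary ergodic toral automorphism, uniqueness and the K-property hold above an explicit algebraic entropy threshold. In the other direction, every non-hyperbolic toral automorphism has a Dini potential with more than one equilibrium state.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $T$ be a homeomorphism of a compact metric space and $\phi$ a continuous function, called a potential. An \textbf{equilibrium state} for $\phi$ is an invariant probability measure maximizing $h(\mu)+\int\phi\,d\mu$, and the maximum is the \textbf{pressure} $P(\phi)$. A system is \textbf{intrinsically ergodic} if the zero potential has exactly one equilibrium state. Bowen (\cite{bowen}) proved that the equilibrium state is unique if $T$ is expansive and has specification, and the Birkhoff sums of $\phi$ vary boundedly along nearby orbits. This covers H\"older potentials on hyperbolic toral automorphisms.

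An ergodic toral automorphism may have eigenvalues of modulus one, and then Bowen's hypotheses fail (see \cite{lind}). It was for these maps that Marcus (\cite{marcus}) introduced \textbf{almost weak specification}, in which the gap needed to join orbit segments may grow with their length $n$. The strength of this property is now well understood for expansive systems. Pavlov (\cite{pavlov}) and Kwietniak, Oprocha and Rams (\cite{KOR}) showed that it does not imply intrinsic ergodicity. Pavlov also located the transition: gaps of order $\ln n$ allow several measures of maximal entropy (\cite{pavlov}), while uniqueness holds if the gaps and the variation of the Birkhoff sums are both $o(\ln n)$ (\cite{pavlov2}).

These results do not decide what happens in Marcus's own examples. To control a H\"older potential along $n$ iterates one must match the neutral coordinate to within a negative power of $n$. This takes a gap of order $\ln n$, which is exactly the size at which counterexamples appear. Haar measure is the only measure of maximal entropy (\cite{berg}), but the uniqueness theorems for non-expansive and partially hyperbolic systems in \cite{CRH}, \cite{CPZ}, \cite{CT}, \cite{SV} and \cite{WW} require control of Birkhoff sums in the neutral direction which a general H\"older potential does not have. We know of no published result that covers even all H\"older potentials of small norm.

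From now on $T$ is the automorphism of $\TT^d=\rr^d/\zz^d$ given by $A\in GL_d(\zz)$. It is \textbf{totally irreducible} if every positive power of $A$ has irreducible characteristic polynomial. Companion matrices of Salem numbers are examples, with $d-2$ eigenvalues on the unit circle.

\begin{theorem}\label{mainthm}
If $T$ is ergodic and totally irreducible, then every H\"older potential has at most one ergodic equilibrium state of positive entropy. This state, when it exists, has the K-property.
\end{theorem}

Nothing is assumed about the size of the potential, its H\"older exponent, or the number of neutral directions. For a general ergodic $T$, let $E^c\subset\rr^d$ be the \textbf{center}, the sum of the real generalized eigenspaces for eigenvalues of modulus one. If $E^c\neq 0$, define
\[
h_*(T)=\max\tfrac1k\,h(T^k|_Y),
\]
where $k\geq1$ and $Y$ runs over the $T^k$-invariant subtori whose tangent space does not contain $E^c$. The quotient by such a subtorus has positive entropy, so $h_*(T)<h(T)$. If $T$ is totally irreducible then $h_*(T)=0$. The hyperbolic case of Theorem~\ref{mainthm} is classical, so that theorem follows from the next one, in which Jordan blocks are allowed.

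\begin{theorem}\label{mainthm2}
If $T$ is ergodic and not hyperbolic, then every H\"older potential has at most one ergodic equilibrium state of entropy greater than $h_*(T)$. This state, when it exists, has the K-property.
\end{theorem}

\begin{corollary}\label{maincor}
Let $T$ be ergodic and not hyperbolic.

{\rm (a)} A H\"older potential $\phi$ has a unique equilibrium state if $P(\phi)>h_*(T)+\max_\mu\int\phi\,d\mu$, the maximum being over invariant measures. This holds whenever $\sup\phi-\inf\phi<h(T)-h_*(T)$.

{\rm (b)} If $T$ is totally irreducible, then every suspension flow over $T$ with a positive H\"older roof function is intrinsically ergodic.
\end{corollary}

We also show that the nonuniqueness found in \cite{pavlov} and \cite{KOR} for specially built subshifts does occur for toral automorphisms. A potential is \textbf{Dini} if its modulus of continuity $\omega$ satisfies $\int_0^1\omega(r)\,dr/r<\infty$.

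\begin{theorem}\label{mainex}
If $T$ is ergodic and not hyperbolic, then some potential with modulus of continuity $O(|\ln r|^{-3/2})$ has two equilibrium states with disjoint supports. Consequently, a toral automorphism is hyperbolic if and only if every Dini potential has a unique equilibrium state.
\end{theorem}

If $\phi$ has an equilibrium state of entropy zero, then that measure is also an equilibrium state for $\beta\phi$ for all $\beta\geq1$, and the system is said to be frozen. Theorem~\ref{mainthm} says that freezing is the only possible source of nonuniqueness in the totally irreducible case. The proof of Theorem~\ref{mainex} produces freezing for a Dini potential. We have not decided whether it can happen for a H\"older one.

\begin{question}
Can a H\"older potential on a totally irreducible ergodic toral automorphism have an equilibrium state of entropy zero?
\end{question}

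The idea behind Theorem~\ref{mainthm2} is that typical orbit segments can be joined at cost $o(\ln n)$, although arbitrary ones cannot. An equilibrium state is Markov up to a polynomially small error. Its distribution in the center is therefore almost invariant under the small displacement created when one piece of orbit is exchanged for another. High entropy supplies many such displacements, and the action of $A$ on $E^c$ spreads them over all small scales. The resulting regularity lets us match center coordinates cheaply.

Section~\ref{defs} sets up a coding and the basic estimates. Section~\ref{center} proves regularity in the center, Section~\ref{unique} proves Theorem~\ref{mainthm2} and Corollary~\ref{maincor}, and Section~\ref{dini} proves Theorem~\ref{mainex}.

\begin{remark}
Several ingredients come from earlier work. The final contradiction, in which each switch between two equilibrium states gains $\ln n$ in entropy, is Pavlov's (\cite{pavlov}), as is the use of an ergodic theorem to locate the switch (\cite{pavlov2}). The product argument for the K-property is Ledrappier's (\cite{ledrappier}). Codings by digits together with a center coordinate were studied by Lindenstrauss and Schmidt (\cite{LS}). Obtaining translation invariance from entropy is a theme of measure rigidity (\cite{KS}), and the potential in Theorem~\ref{mainex} is modeled on Hofbauer's (\cite{hofbauer}).
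\end{remark}

\section{Definitions and preliminaries}\label{defs}

Throughout, $T$ is ergodic, meaning that no eigenvalue of $A$ is a root of unity, and $E^c\neq0$. Until Section~\ref{dini}, $\phi$ is H\"older with exponent $\alpha\leq1$. We write $P=P(\phi)$ and $\phi_n=\sum_{t=0}^{n-1}\phi\circ T^t$. Equilibrium states exist because $T$ is entropy-expansive (\cite{bowen2}), and almost every ergodic component of one is again an equilibrium state. See \cite{walters} for general background.

The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on $A$, $\phi$, the coding and the equilibrium states under discussion, but not on lengths or scales.

Write $\rr^d=E^s\oplus E^c\oplus E^u$ for the stable, center and unstable splitting, $y=y^s+y^c+y^u$ for the components of a vector, $E^{su}=E^s\oplus E^u$, and $R=A|_{E^c}$. We use a Euclidean norm in which the three spaces are orthogonal. There is $\theta\in(0,1)$ such that for $t\geq0$,
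\begin{equation}\label{growth}
\|A^t|_{E^s}\|\leq C\theta^t,\qquad \|A^{-t}|_{E^u}\|\leq C\theta^t,\qquad \|R^{\pm t}\|\leq C(1+t)^d.
\end{equation}

For measures, $\|\cdot\|$ is the total variation norm and $\tau_v$ is translation by $v$. We write $H$ for Shannon entropy and use two standard inequalities for a random variable $X$ with at most $K$ values. Fano's inequality says that if $X$ differs from some function of $Y$ with probability $q$, then
\[
H(X\mid Y)\leq -q\ln q-(1-q)\ln(1-q)+q\ln K.
\]
Pinsker's inequality says that for any random variables $U$ and $S$,
\[
\EE\|\mathrm{law}(U\mid S,X)-\mathrm{law}(U\mid S)\|\leq\sqrt{2\big(H(X\mid S)-H(X\mid S,U)\big)}.
\]

\begin{definition}
Fix a cube $\Omega=a+[0,1)^d$. For $x\in\TT^d$ let $x_t\in\Omega$ be the lift of $T^tx$. The \textbf{digits} and \textbf{center coordinates} of $x$ are
\[
m_t=x_{t+1}-Ax_t\in\zz^d,\qquad z_t=x_t^c.
\]
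We write $m_I$ for the digits indexed by an interval $I$, put $w_n=m_{[0,n)}$, and let $\mathcal{L}_n$ be the set of all words $w_n(x)$.
\end{definition}

The digits take finitely many values, and $z_{t+1}=Rz_t+m_t^c$. If $x$ and $y$ have the same digits on $[-\ell,\ell)$, then $A^{\pm\ell}(x_0-y_0)\in\Omega-\Omega$, and so
\begin{equation}\label{close}
|x_0-y_0|\leq C\theta^\ell+|z_0(x)-z_0(y)|.
\end{equation}

\begin{definition}
The cube $\Omega$ is \textbf{adapted} to $\mu$ if $\mu\{x:\mathrm{dist}(x_0,\partial\Omega)\leq r\}\leq Cr^{1/2}$ for all $r>0$.
\end{definition}

By Fubini's theorem, $\int\mathrm{dist}(x_0,\partial\Omega)^{-1/2}\,d\mu<\infty$ for almost every $a$. So any finitely many measures have a common adapted cube.

\begin{lemma}\label{fewwords}
Let $\Xi\subset\rr^d$ and $\Delta\geq1$ satisfy $\mathrm{diam}\,A^t\Xi\leq\Delta$ for $0\leq t\leq n$. Then $w_n$ takes at most $(Cn\Delta)^d$ values on the image of $\Xi$ in $\TT^d$.
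\end{lemma}

\begin{proof}
The word of $\xi\in\Xi$ is determined by the integer translates of $\Omega$ containing $\xi,A\xi,\ldots,A^n\xi$. It is thus determined by the position of $\xi$ relative to at most $Cn\Delta$ affine hyperplanes, and $K$ hyperplanes give at most $(CK)^d$ sign patterns.
\end{proof}

\begin{lemma}\label{entropy}
For every invariant measure $\mu$, the digit process has entropy $h(\mu)$, and
\[
H(m_0\mid m_{(-\infty,0)},z_0)=H(m_{-1}\mid m_{[0,\infty)},z_0)=h(\mu).
\]
In particular, $H(w_n\mid m_{(-\infty,0)},z_0)=nh(\mu)$.
\end{lemma}

\begin{proof}
Let $\hat z$ be $z_0$ rounded to precision $n^{-d-1}$, so that $H(\hat z)\leq C\ln n$. For $0\leq t\leq n$, the pair $(\hat z,m_{[0,t)})$ determines $z_t$ to within $C/n$. By (\ref{close}) with $\ell=\lceil\ln n\rceil$, the pair $(\hat z,m_{[-\ell,n+\ell)})$ determines each of $x_0,\ldots,x_n$ to within $o(1)$. By Fano's inequality it determines, up to entropy $o(n)$, their cells in any fixed finite partition with null boundaries. This gives the first claim.

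Now let $\xi$ be a finite partition of $E^c$ whose boundaries are null for the law of $z_0$. In the same way, $H(\xi(z_t)\mid\hat z,m_{[0,t)})=o(1)$ uniformly in $0\leq t<n$. Hence
\begin{align*}
nh(\mu)-C\ln n&\leq H(w_n\mid m_{(-\infty,0)},\hat z)=\sum_{t=0}^{n-1}H(m_t\mid m_{(-\infty,t)},\hat z)\\
&\leq nH(m_0\mid m_{(-\infty,0)},\xi(z_0))+o(n).
\end{align*}
Let $n\to\infty$ and then refine $\xi$. This gives $H(m_0\mid m_{(-\infty,0)},z_0)\geq h(\mu)$, and the opposite inequality is clear. The second equality is proved by reversing time, and the last statement follows from the chain rule.
\end{proof}

\begin{lemma}\label{dense}
For $0<\epsilon<1/2$, every $y\in\rr^d$ is congruent modulo $\zz^d$ to some $p+e$ with $p\in E^{su}$, $e\in E^c$, $|p|\leq\epsilon^{-C}$ and $|e|\leq\epsilon$.
\end{lemma}

\begin{proof}
Choose $q\geq1$ with $|\lambda^q-1|<1$ for all eigenvalues $\lambda$ of $R$. Some power $B$ of $A^q-I$ satisfies $\|B|_{E^c}\|\leq1/2$, and $B$ is nonsingular by ergodicity. We may assume $|y|\leq C$. Put $y_0=y^c$, let $n_i$ be a lattice point nearest to $y_i$, and put $y_{i+1}=B^{-1}(y_i-n_i^c)$. All $y_i$ and $n_i$ are bounded, and
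\[
y^c=\Big(\sum_{i<k}B^in_i\Big)^c+B^ky_k.
\]
Take $k=\lceil C\ln(1/\epsilon)\rceil$, $e=B^ky_k$ and $p=y-e-\sum_{i<k}B^in_i$.
\end{proof}

\begin{lemma}\label{shadow}
Suppose that $X_{t+1}=AX_t+a_t+j_t$ for $0\leq t<N$, where $X_t,j_t\in\rr^d$ and $a_t\in\zz^d$. Then there are $Y_0,\ldots,Y_N\in\rr^d$ with $Y_{t+1}=AY_t+a_t$ and
\[
|Y_t-X_t|\leq C\sum_i\theta^{|t-i|}|j_i|+CN^d\sum_i|j_i^c|.
\]
\end{lemma}

\begin{proof}
Take $Y_t=X_t+\sum_{i\geq t}A^{t-1-i}j_i^u-\sum_{i<t}A^{t-1-i}(j_i^s+j_i^c)$ and use (\ref{growth}).
\end{proof}

The next bound is a consequence of almost weak specification with logarithmic gaps. We include the proof of the form that we need.

\begin{lemma}\label{upper}
For every $n\geq2$ and every random point $Y$ of $\TT^d$,
\[
H(w_n(Y))+\EE\phi_n(Y)\leq nP+C\ln n.
\]
\end{lemma}

\begin{proof}
We may assume that $n$ is large. Fix $r>0$ so small that two points whose orbits stay within $r$ at times $0,\ldots,n$ differ by a vector $v$ with $|A^tv|\leq r$ at those times. Call a set $E$ separated if it contains no such pair of distinct points.

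Let $E$ be separated and $y^{(1)},\ldots,y^{(k)}\in E$. Put $\epsilon=n^{-d-1-1/\alpha}$, and let $g$ be a large constant multiple of $\lceil\ln n\rceil$. By Lemma~\ref{dense} we can successively choose $e_i\in E^c$ with $|e_i|\leq\epsilon$ so that the orbit segments of length $n+2g$ starting at the points $T^{-g}y^{(i)}+e_i$ are joined by jumps which lie in $E^{su}$ and have size at most $\epsilon^{-C}$. By Lemma~\ref{shadow}, one orbit follows all of the segments $y^{(i)},\ldots,T^ny^{(i)}$ with error at most
\[
C\theta^g\epsilon^{-C}+C(n+2g)^d\epsilon\leq n^{-1/\alpha}.
\]
The $|E|^k$ orbits so obtained are $(k(n+2g),r/2)$-separated, and their Birkhoff sums are at least $\sum_i\phi_n(y^{(i)})-Ck\ln n$. Letting $k\to\infty$, the variational principle gives $\sum_{y\in E}e^{\phi_n(y)}\leq n^Ce^{nP}$.

For each $w\in\mathcal{L}_n$ choose a point with word $w$ at which $\phi_n$ is within $1$ of its supremum $s_w$ over such points. By Lemma~\ref{fewwords}, each chosen point fails to be separated from at most $n^C$ others, so the chosen points split into at most $n^C+1$ separated sets. Thus $\sum_we^{s_w}\leq n^Ce^{nP}$. By Jensen's inequality, the left side of the lemma is at most $\ln\sum_we^{s_w}$.
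\end{proof}

\section{Regularity in the center}\label{center}

In this section we make the following assumption, which always holds after $A$ is replaced by a suitable power:
\begin{equation}\label{noroots}
\text{no ratio of two distinct eigenvalues of $R$ is a root of unity.}
\end{equation}

We start with an arithmetic lemma. It uses this consequence of Baker's theorem (\cite{baker}, Theorem 3.1): if $\zeta$ is algebraic, has modulus one and is not a root of unity, then $|\zeta^q-1|\geq(2q)^{-C(\zeta)}$ for all $q\geq1$. We write $\rr[R]$ for the algebra of real polynomials in $R$, with the operator norm.

\begin{lemma}\label{sums}
For every $M$ there is $\sigma>0$ such that the following holds for all large $L$. If $J\subset[-L,L]\cap\zz$ and $|J|\geq L^{1-\sigma}$, then every $f\in\rr[R]$ with $\|f\|\leq L^{-d-1}$ is within $L^{-M}$ of a sum of at most $L$ terms $\pm R^t$ with $t\in J$, repetitions being allowed.
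\end{lemma}

\begin{proof}
Let $\lambda_1,\ldots,\lambda_r$ be the roots of the minimal polynomial of $R$, with multiplicity. Put $\Lambda=\lfloor L^b\rfloor$. We will choose $b\in(0,1)$ depending only on $A$, then an integer $k$ depending on $M$, and then $\sigma$.

By the pigeonhole principle there is a set $Q$ of at least $\Lambda^{1/2}$ integers in $[0,\Lambda)$ such that
\begin{equation}\label{bohr}
|\lambda_i^q-1|\leq\Lambda^{-1/(3d)}\quad\text{for all $q\in Q-Q$ and all $i$.}
\end{equation}
We first find $t_0$ and positive $q_1,\ldots,q_{k+r}\in Q-Q$ with
\begin{equation}\label{cube}
t_0+\sum_{i\in I}q_i\in J\quad\text{for all }I\subset\{1,\ldots,k+r\}.
\end{equation}
The argument is that of Szemer\'edi's cube lemma (\cite{szemeredi}). Suppose that $J'$ consists of $\beta\Lambda$ out of $\Lambda$ consecutive integers, where $\beta\geq4\Lambda^{-1/2}$. By Cauchy--Schwarz,
\[
\sum_{q,q'\in Q}|(J'+q)\cap(J'+q')|\geq|Q|^2\beta^2\Lambda/2,
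\]
and the diagonal terms contribute at most half of the right side. So $|J'\cap(J'-q)|\geq\beta^2\Lambda/4$ for some positive $q\in Q-Q$. We can start from a subset of $J$ with $\beta\geq L^{-\sigma}/4$, and repeat this step $k+r$ times if $\sigma<b2^{-k-r-2}$. This proves (\ref{cube}).

Let $1\leq q\leq\Lambda$. Both $R^q-I$ and the value at $R$ of the polynomial $(x^q-\lambda_i^q)/(x-\lambda_i)$ have norm at most $\Lambda^C$. By Baker's theorem and (\ref{noroots}), their eigenvalues have modulus at least $\Lambda^{-C}$. So their inverses, which are polynomials in $R$, have norm at most $\Lambda^C$. Dividing by $x-\lambda_i$ with remainder, we see that every $f\in\mathbb{C}[R]$ can be written as
\[
f=aI+(R^q-\lambda_i^qI)f',\qquad |a|,\|f'\|\leq\Lambda^C\|f\|.
\]
Apply this successively for $i=1,\ldots,r$, with $q=q_{k+i}$. The last remainder is multiplied by a multiple of the minimal polynomial, and so disappears. Let $\Sigma$ be the set of subset sums of $q_{k+1},\ldots,q_{k+r}$. Expanding and taking real parts, we find that every $f\in\rr[R]$ is a real combination of the $R^s$, $s\in\Sigma$, with coefficients at most $\Lambda^C\|f\|$.

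Rounding these coefficients to integers leaves an error of norm at most $\Lambda^C$, whatever $f$ is. Hence there are $C_1,C_2\geq1$, depending only on $A$, such that for $\|f\|\leq\Lambda^{C_1}$ and $1\leq q\leq\Lambda$,
\[
f=g+(R^q-I)f',\qquad f'\in\rr[R],\quad \|f'\|\leq\Lambda^{C_1},
\]
where $g$ is a sum of at most $\Lambda^{C_2}$ terms $\pm R^s$ with $s\in\Sigma$. Set $b=1/(2C_2)$.

If $\|f\|\leq L^{-d-1}$, then $\|R^{-t_0}f\|\leq1$. Starting from $R^{-t_0}f$ and using $q_1,\ldots,q_k$ in turn, we get
\[
f=\sum_{j=0}^{k-1}R^{t_0}g_j\prod_{i=1}^j(R^{q_i}-I)+R^{t_0}f_k\prod_{i=1}^k(R^{q_i}-I).
\]
By (\ref{cube}), the sum expands into at most $2^k\Lambda^{C_2}\leq L$ terms $\pm R^t$ with $t\in J$. On each generalized eigenspace, $R^{q_i}-I$ is a scalar bounded by (\ref{bohr}) plus a nilpotent operator of norm at most $C\Lambda^d$, and any product of $d$ of these nilpotent operators vanishes. So the last term has norm at most $2^kL^C\Lambda^{-(k-d)/(3d)}$. This is less than $L^{-M}$ if $k$ is large enough.
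\end{proof}

For the rest of the section, $\mu$ is an ergodic equilibrium state with entropy $h$, the cube $\Omega$ is adapted to $\mu$, and $x$ is a random point with law $\mu$. For a large integer $\ell$ we put $\delta=\theta^\ell$. The next lemma is the approximate Markov property.

\begin{lemma}\label{markov}
There is $\gamma_0>0$ such that the following holds for all large $\ell$. Let $V$ be a random vector in $E^c$, defined jointly with $x$, such that $|V-z_0|\leq\delta$. Put $S=(m_{[-\ell,\ell)},V)$. Then
\[
H(m_\ell\mid S)\leq h+\delta^{\gamma_0}\quad\text{and}\quad H(m_{-\ell-1}\mid S)\leq h+\delta^{\gamma_0}.
\]
\end{lemma}

\begin{proof}
Form the stationary Markov chain
\[
\cdots\to X_t\to S_t\to X'_t\to X_{t+1}\to\cdots
\]
in which $(X_t,S_t)$ and $(X'_t,S_t)$ both have the law of $(x,S)$, and $X_{t+1}=TX'_t$. Put $a_t=m_0(X_t)$. Since $X_t$ and $X'_t$ have the same digits on $[-\ell,\ell)$, the word in $S_t$ is $a_{[t-\ell,t+\ell)}$. Moreover, $a_\ell=m_\ell(X'_0)$ and $a_{-\ell-1}=m_{-\ell-1}(X_0)$.

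Let $\bar h$ be the entropy of the process $(a_t)$. The $a_t$ with $t<\ell$ are functions of the chain up to $S_0$. By the Markov property,
\[
\bar h=H(a_\ell\mid a_{(-\infty,\ell)})\geq H(a_\ell\mid S_0)=H(m_\ell\mid S).
\]
Reversing time gives $\bar h\geq H(m_{-\ell-1}\mid S)$. It remains to bound $\bar h$.

Regard the $X_t$ as points of $\Omega$. By (\ref{close}), $X_{t+1}=AX_t+a_t+j_t$ with $|j_t|\leq C\delta$. Lemma~\ref{shadow} gives $Y_0,\ldots,Y_N$ with $Y_{t+1}=AY_t+a_t$ and $|Y_t-X_t|\leq\Delta:=CN^{d+1}\delta$. Take $N=\lfloor\delta^{-2\gamma_0}\rfloor$, with $\gamma_0$ so small that $N\Delta^\alpha+N^2\Delta^{1/2}\to0$.

Each $X_t$ has law $\mu$. So $\EE\phi_N(Y_0)=N\int\phi\,d\mu+o(1)$, and outside an event of probability $CN\Delta^{1/2}$ all $Y_t$ lie in $\Omega$. In that case $w_N(Y_0)=a_{[0,N)}$. Fano's inequality and Lemma~\ref{upper} now give
\[
N\bar h\leq H(a_{[0,N)})\leq H(w_N(Y_0))+C\leq N\Big(P-\int\phi\,d\mu\Big)+C\ln N.
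\]
As $\mu$ is an equilibrium state, $\bar h\leq h+C(\ln N)/N\leq h+\delta^{\gamma_0}$.
\end{proof}

The \textbf{displacement} of a word $\omega=\omega_0\ldots\omega_{n-1}$ is $D(\omega)=\sum_iA^{-i-1}\omega_i\in\zz^d$. Thus $D(w_n(x))=A^{-n}x_n-x_0$. Let $\mathcal{F}$ be the family of $A$-invariant rational subspaces of $\rr^d$ which do not contain $E^c$.

\begin{lemma}\label{coset}
For all $n\geq2$ and $F\in\mathcal{F}$, each coset of $F$ contains the displacements of at most $n^Ce^{nh_*(T)}$ words of $\mathcal{L}_n$. The constant does not depend on $F$.
\end{lemma}

\begin{proof}
If $D(w_n(x))=D(w_n(y))$, then $A^n(x_0-y_0)=x_n-y_n$, and so $|A^t(x_0-y_0)|\leq Cn^d$ for $0\leq t\leq n$. By Lemma~\ref{fewwords}, each displacement comes from at most $n^C$ words.

The difference of two displacements in the same coset is a lattice point of
\[
\{v\in F:|A^nv^s|\leq C,\ |v^c|\leq Cn^d,\ |v^u|\leq C\}.
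\]
The unit neighborhood of this set in $F$ lies in a set of the same form. Since $F$ is the orthogonal sum of its intersections with $E^s$, $E^c$ and $E^u$, that set has volume at most $n^C|\det(A|_{F\cap E^s})|^{-n}$. Lattice points are uniformly separated, so their number obeys a bound of the same form. Finally $|\det(A|_F)|=1$, so $-\ln|\det(A|_{F\cap E^s})|$ is the entropy of $T$ on the subtorus tangent to $F$. This is at most $h_*(T)$.
\end{proof}

\begin{definition}\label{nondeg}
An ergodic measure $\mu$ is \textbf{nondegenerate} if there are $h'<h(\mu)$ and sets $\mathcal{G}_n\subset\mathcal{L}_n$ such that

\noindent$\bullet$ $\mu(w_n\in\mathcal{G}_n)\to1$ and $|\mathcal{G}_n|=e^{nh(\mu)+o(n)}$;

\noindent$\bullet$ for large $n$, each coset of each $F\in\mathcal{F}$ contains the displacements of at most $e^{nh'}$ words of $\mathcal{G}_n$.
\end{definition}

By Lemma~\ref{coset} and the Shannon--McMillan theorem, every ergodic measure with entropy greater than $h_*(T)$ is nondegenerate. We will need the more general notion for the K-property. Since $\{0\}\in\mathcal{F}$, a nondegenerate measure has positive entropy.

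Let $G$ be uniform on the unit ball of $E^c$ and independent of $x$, and let $\rho_\epsilon$ be the law of $z_0+\epsilon G$. The following is the main step of the paper.

\begin{proposition}\label{smooth}
If the equilibrium state $\mu$ is nondegenerate, then for every $\kappa>0$,
\[
\lim_{\epsilon\to0}\ \sup_{v\in E^c,\ |v|\leq\epsilon^\kappa}\|\tau_v\rho_\epsilon-\rho_\epsilon\|=0.
\]
\end{proposition}

\begin{proof}
We work at the scale $\delta=\theta^\ell$, and relate it to $\epsilon$ at the end. All $o(1)$ terms are deterministic, uniform in the time $t$, and refer to $\ell\to\infty$. Put
\[
\gamma=\tfrac1{10}\min(\gamma_0,1/d),\qquad L=\lfloor\delta^{-\gamma}\rfloor,\qquad\eta=\delta^{2\gamma},\qquad W=C_4\ell,
\]
where the integer $C_4\geq2$ is chosen as follows. Put two words of $\mathcal{G}_W$ in the same \textbf{class} if they have the same last $2\ell$ letters and the center components of their displacements lie in the same cell of a fixed grid with cells of diameter $\delta^4$. These components have size at most $CW^{d+1}\leq1/\delta$ for large $\ell$. So there are at most $\delta^{-C_3}$ classes, with $C_3$ independent of $C_4$. Choose $C_4$ so that
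\begin{equation}\label{chooseW}
e^{-W(h-h')}\leq\delta^{C_3+1}.
\end{equation}
For large $\ell$ we have $W\leq L$, and $\|R^t\|\leq1/\delta$ whenever $|t|\leq2L$.

\medskip\noindent\emph{Step 1: a slowly varying conditional law.}
Let $U$ be independent of $x$ and uniform on the ball $B\subset E^c$ of radius $\delta^2$ about $0$. For $0\leq t\leq2L$ put
\[
V_t=R^{-t}z_t+U,\qquad S_t=(m_{[t-\ell,t+\ell)},V_t),
\]
and let $\nu_t(S)$ be the law of $U$ given $S_t=S$. Since
\begin{equation}\label{update}
V_{t+1}=V_t+R^{-t-1}m_t^c,
\end{equation}
the pairs $(S_t,m_{t+\ell})$ and $(S_{t+1},m_{t-\ell})$ determine each other.

We have $|R^tV_t-z_t|\leq\delta$, so $H(m_{t+\ell}\mid S_t)\leq h+\delta^{\gamma_0}$ by Lemma~\ref{markov}. On the other hand, $H(m_{t+\ell}\mid S_t,U)\geq h$ by Lemma~\ref{entropy}. The same two bounds hold for $m_{t-\ell}$ and $S_{t+1}$. By Pinsker's inequality, both $\nu_t(S_t)$ and $\nu_{t+1}(S_{t+1})$ are within expected distance $\sqrt{2\delta^{\gamma_0}}$ of the law of $U$ given $(S_t,m_{t+\ell})$. Their expected distance is therefore at most $\delta^{4\gamma}$. By summing and using Markov's inequality, for $s,t\in[0,2L]$ we get
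\begin{equation}\label{slow}
\mathbb{P}\big(\|\nu_s(S_s)-\nu_t(S_t)\|>\eta\big)\leq2\delta^\gamma.
\end{equation}

We use an explicit version of $\nu_t$. For a word $u$ of length $2\ell$, define the measure $\sigma_{t,u}(E)=\mu(m_{[t-\ell,t+\ell)}=u,\ R^{-t}z_t\in E)$. The density of $S_t$ at $(u,V)$ is $\sigma_{t,u}(V+B)/\mathrm{vol}(B)$. Where this is positive, $\nu_t(u,V)$ is the image under $y\mapsto V-y$ of the normalized restriction of $\sigma_{t,u}$ to $V+B$.

Let $B'$ be the closed $\delta^3$-neighborhood of the sphere $\partial B$. Call $(u,V)$ \textbf{$t$-regular} if $\sigma_{t,u}(V+B')<\eta\,\sigma_{t,u}(V+B)$. Integrating the density shows that $S_t$ fails to be $t$-regular with probability at most
\[
\frac{\mathrm{vol}(B')}{\eta\,\mathrm{vol}(B)}\leq\frac{C\delta}{\eta}=o(1).
\]
If $|v|\leq\delta^3$, the symmetric difference of $V+B$ and $V+v+B$ lies in $V+B'$. So if $(u,V)$ and $(u,V+v)$ are both $t$-regular, then
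\begin{equation}\label{translate}
\|\nu_t(u,V+v)-\tau_v\nu_t(u,V)\|\leq2\eta.
\end{equation}

\medskip\noindent\emph{Step 2: many continuations preserve this law.}
Let $0\leq t<L$ and $\omega^{(t)}=m_{[t+\ell,t+\ell+W)}$. Then $S_{t+W}=\Phi_t(S_t,\omega^{(t)})$, where $\Phi_t((u,V),\omega)$ is defined for every word $\omega$ of length $W$: its word consists of the last $2\ell$ letters of $\omega$, and its vector is computed from $V$ by (\ref{update}), with the digits read from $u\omega$. If $\omega$ and $\omega'$ are in the same class, then $\Phi_t(S,\omega)$ and $\Phi_t(S,\omega')$ have the same word, and their vectors differ by
\begin{equation}\label{loop}
v=R^{-t-\ell}\big(D(\omega)-D(\omega')\big)^c,\qquad|v|\leq\delta^3.
\end{equation}

Let $\Gamma_t$ be the set of $\omega\in\mathcal{G}_W$ such that $\Phi_t(S_t,\omega)$ is $(t+W)$-regular and
\[
\|\nu_{t+W}(\Phi_t(S_t,\omega))-\nu_t(S_t)\|\leq\eta.
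\]
This set is a function of $S_t$. By Step 1, it contains $\omega^{(t)}$ with probability $1-o(1)$. Together with Lemma~\ref{entropy}, this gives
\[
Wh\leq H(\omega^{(t)}\mid S_t)\leq\EE\ln\max(1,|\Gamma_t|)+o(W).
\]
So the nonnegative variable $\ln|\mathcal{G}_W|-\ln\max(1,|\Gamma_t|)$ has expectation $o(W)$. By Markov's inequality there is $\beta=\delta^{o(1)}$ such that $|\Gamma_t|\geq\beta|\mathcal{G}_W|$ with probability $1-o(1)$.

Call $t\in[0,L)$ \textbf{good} if $|\Gamma_t|\geq\beta|\mathcal{G}_W|$ and $\|\nu_t(S_t)-\nu_0(S_0)\|\leq\eta$. By (\ref{slow}), each $t$ is good with probability $1-o(1)$. Hence, with probability $1-o(1)$, at least $L/2$ times are good. Fix such an outcome and write $\nu=\nu_0(S_0)$. If $t$ is good and $\omega,\omega'\in\Gamma_t$ are in the same class, then (\ref{translate}) at time $t+W$ and the triangle inequality give
\begin{equation}\label{invariant}
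\|\tau_v\nu-\nu\|\leq6\eta\quad\text{for the vector $v$ in (\ref{loop}).}
\end{equation}

\medskip\noindent\emph{Step 3: one pair of words works at many times.}
Fix $F\in\mathcal{F}$. In this step all sums are over good $t$. We have $\sum_t|\Gamma_t|\geq\beta L|\mathcal{G}_W|/2$. The classes with fewer than $\beta\delta^{C_3}|\mathcal{G}_W|/4$ elements contribute at most $\beta L|\mathcal{G}_W|/4$ to this sum. So some class $\mathcal{C}$ satisfies
\[
|\mathcal{C}|\geq\beta\delta^{C_3}|\mathcal{G}_W|/4\quad\text{and}\quad\sum_t|\Gamma_t\cap\mathcal{C}|\geq\beta L|\mathcal{C}|/4.
\]
By Cauchy--Schwarz, $\sum_t|\Gamma_t\cap\mathcal{C}|^2\geq\beta^2L|\mathcal{C}|^2/16$. By nondegeneracy and (\ref{chooseW}), the number of pairs $(\omega,\omega')\in\mathcal{C}^2$ with $D(\omega)-D(\omega')\in F$ is at most $e^{Wh'}|\mathcal{C}|\leq\delta^{1-o(1)}|\mathcal{C}|^2$. Therefore some pair in $\mathcal{C}^2$ with $D(\omega)-D(\omega')\notin F$ lies in $\Gamma_t\times\Gamma_t$ for at least $\beta^2L/32$ good times $t$.

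\medskip\noindent\emph{Step 4: all small translations.}
Apply Step 3 to $F=\{0\}$. Enlarge $F$ to the smallest invariant subspace containing it and the difference just found, and repeat until $F\supset E^c$. After $r\leq d$ steps we have vectors $n_1,\ldots,n_r\in\zz^d$ and sets $J_1,\ldots,J_r\subset[-2L,2L]\cap\zz$ such that

\noindent$\bullet$ $|n_i|\leq C^W\leq\delta^{-C}$, $|n_i^c|\leq1$, and $|J_i|\geq L^{1-o(1)}$;

\noindent$\bullet$ the span of the vectors $A^jn_i$, $0\leq j<d$, contains $E^c$;

\noindent$\bullet$ translation by $R^tn_i^c$ moves $\nu$ by at most $6\eta$ for each $t\in J_i$, by (\ref{invariant}).

Choose a basis of that span among the integer vectors $A^jn_i$. Its matrix has a maximal minor of modulus at least $1$. By Cramer's rule, every $v\in E^c$ is a combination of this basis with coefficients at most $\delta^{-C}|v|$. Taking center components gives
\[
v=\sum_if_in_i^c,\qquad f_i\in\rr[R],\quad\|f_i\|\leq\delta^{-C}|v|.
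\]
So there is a constant $K$ such that $\|f_i\|\leq(2L)^{-d-1}$ whenever $|v|\leq\delta^K$. Now fix any $M$; note that $K$ does not depend on it. By Lemma~\ref{sums}, for large $\ell$ every such $v$ is within $\delta^M$ of a sum $v'$ of at most $2dL$ vectors $\pm R^tn_i^c$ with $t\in J_i$. Then $\|\tau_{v'}\nu-\nu\|\leq12dL\eta\leq12d\delta^\gamma$.

Given $S_0$, the law of $z_0=V_0-U$ is a reflected translate of $\nu$. Translation by $v-v'$ moves the law of $\epsilon G$ by at most $C\delta^M/\epsilon$. Convolving and then averaging over all outcomes, we obtain
\[
\sup_{|v|\leq\delta^K}\|\tau_v\rho_\epsilon-\rho_\epsilon\|\leq o(1)+C\delta^M/\epsilon.
\]
Finally, take $M=2K/\kappa$, and let $\ell$ be the largest integer with $\delta^K\geq\epsilon^\kappa$. Then $\delta^M=O(\epsilon^2)$, and the proposition follows.
\end{proof}

\section{Uniqueness}\label{unique}

We keep assumption (\ref{noroots}) in the next two statements. In both, $\mu_0$ and $\mu_1$ are ergodic equilibrium states which are nondegenerate for the coding given by a common adapted cube. The first says that their center coordinates can be matched far more cheaply than Lemma~\ref{dense} allows.

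\begin{lemma}\label{couple}
For each small $\epsilon>0$ there are jointly distributed $Z,Z',e\in E^c$ and $p\in E^{su}$ such that $Z$ and $Z'$ have the laws of $z_0$ under $\mu_0$ and $\mu_1$,
\[
Z'-Z\equiv p+e\pmod{\zz^d},\qquad|e|\leq2\epsilon,\qquad|p|\leq\epsilon^{-C},
\]
and $\ln(1+|p|)/\ln(1/\epsilon)\to0$ in probability as $\epsilon\to0$.
\end{lemma}

\begin{proof}
Fix $\kappa\in(0,1)$. Let $p_0$ be uniform on the ball of radius $\epsilon^{-\kappa}$ in $E^{su}$, and let $Y=Z+\epsilon G+p_0\bmod\zz^d$, the three summands being independent. By Lemma~\ref{dense}, every element of $\TT^d$ is the sum of a vector in $E^{su}$ of size at most $\epsilon^{-\kappa/2}$ and a vector in $E^c$ of size at most $\epsilon^{c\kappa}$. The first moves the law of $p_0$ by $o(1)$. The second moves the law of $Z+\epsilon G$ by $o(1)$, by Proposition~\ref{smooth}. So every translation of $\TT^d$ moves the law of $Y$ by $o(1)$, uniformly. Averaging over translations shows that this law is within $o(1)$ of Haar measure.

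The same holds for $Y'=Z'+\epsilon G'+p_0'$, built from $\mu_1$. So we may couple the two constructions in such a way that $Y=Y'$ with probability $1-o(1)$. On this event take $p=p_0-p_0'$ and $e=\epsilon(G-G')$. Off it, use Lemma~\ref{dense}. To finish, let $\kappa$ tend to $0$ slowly enough as $\epsilon\to0$.
\end{proof}

\begin{proposition}\label{equal}
The measures $\mu_0$ and $\mu_1$ are equal.
\end{proposition}

\begin{proof}
Suppose not. We build a random orbit which switches $k$ times between the two measures, and show that it violates Lemma~\ref{upper}. Fix $k$, let $n\to\infty$, and put $N=(2k+2)n$ and $\epsilon=n^{-d-1-4/\alpha}$. For $1\leq i\leq k$, choose $t_i$ independently and uniformly from the integers in $I_i=[2in,(2i+1)n)$. Put $t_0=0$, $t_{k+1}=N$ and $\mathbf{t}=(t_1,\ldots,t_k)$. Indices of $\mu_i$ are read modulo $2$.

Given $\mathbf{t}$, we choose points $x^{(i)}$ with laws $\mu_i$, starting with $x^{(0)}$. Once $x^{(i-1)}$ is chosen, let $Z$ be its center coordinate at time $t_i-t_{i-1}$. Sample $(Z',p,e)$ conditionally on $Z$ from the coupling of $\mu_{i-1}$ with $\mu_i$ in Lemma~\ref{couple}. Then sample $x^{(i)}$ from $\mu_i$ conditionally on $z_0=Z'$, with no other dependence on earlier choices.

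For $t_i\leq t<t_{i+1}$ put $X_t=x^{(i)}_{t-t_i}$ and $a_t=m_{t-t_i}(x^{(i)})$, and define $X_N$ from the last segment. Given $\mathbf{t}$, the $i$th block of digits is independent of the earlier blocks conditionally on $z_0(x^{(i)})$. By Lemma~\ref{entropy}, its entropy given those blocks is at least $(t_{i+1}-t_i)h(\mu_i)$. Since both measures are equilibrium states,
\begin{equation}\label{free}
H(a_{[0,N)}\mid\mathbf{t})+\EE\sum_{t<N}\phi(X_t)\geq NP.
\end{equation}

Modulo $\zz^d$, the sequence $(X_t)$ is an orbit except for a jump $p_i+e_i$ at each $t_i$. Here $e_i\in E^c$, $|e_i|\leq2\epsilon$, and $p_i\in E^{su}$ differs boundedly from the vector $p$ of Lemma~\ref{couple}. Lemma~\ref{shadow} gives a random point $Y\in\TT^d$ with
\[
\mathrm{dist}(T^tY,X_t)\leq\Delta_t:=C\sum_{i=1}^k\theta^{|t-t_i|}(1+|p_i|)+CkN^d\epsilon.
\]
Condition on $\mathbf{t}$ and put $d_t=\min_{1\leq i\leq k}|t-t_i|$. There is a constant $C_5$ such that $\Delta_t,\Delta_{t+1}\leq n^{-4/\alpha}$ when $d_t\geq C_5\ln n$. For each fixed $\kappa>0$, we also have $\Delta_t,\Delta_{t+1}\to0$ in probability, uniformly in $\mathbf{t}$ and in the $t$ with $d_t\geq\kappa\ln n$.

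Away from the jumps, $m_t(Y)\neq a_t$ requires $X_s$ to be within $\Delta_s$ of $\partial\Omega$ for $s=t$ or $s=t+1$. The cube is adapted, so this has probability at most $Cn^{-2}$ when $d_t\geq C_5\ln n$. It has probability $o(1)$ at the $O(\ln n)$ other times with $d_t\geq\kappa\ln n$. At most $k(2\kappa\ln n+1)$ times remain. Apply Fano's inequality to each digit and recall that $\kappa$ is arbitrary. This gives
\[
H(a_{[0,N)}\mid w_N(Y),\mathbf{t})=o(\ln n).
\]
The same three ranges give $\sum_{t<N}\EE|\phi(T^tY)-\phi(X_t)|=o(\ln n)$. So (\ref{free}) yields
\begin{equation}\label{cheap}
H(w_N(Y)\mid\mathbf{t})+\EE\phi_N(Y)\geq NP-o(\ln n).
\end{equation}

We now show that the switching times can almost be read from $Y$. Let $\hat Y$ consist of $w_N(Y)$ and of $z_0(Y)$ rounded to precision $N^{-d-1}$. By (\ref{close}), $\hat Y$ determines $T^tY$ to within $o(1)$ for all $t\in\bigcup_iI_i$. Choose a continuous $f$ with $\int f\,d\mu_i=(-1)^i$. Then there are uniformly bounded functions $f_t$ of $\hat Y$ such that $f_t=f(X_t)+o(1)$ for all $t\in\bigcup_iI_i$ with $d_t\geq C_5\ln n$.

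By the pointwise ergodic theorem for $T$ and $T^{-1}$, the following holds with probability $1-o(1)$. For every $s\geq(\ln n)^2$, the sum of $f_t$ over $[t_i-s,t_i)$ has sign $(-1)^{i-1}$ and the sum over $[t_i,t_i+s)$ has sign $(-1)^i$, whenever the interval in question lies in $I_i$. On this event, any $s\in I_i$ maximizing $(-1)^{i-1}\sum_{2in\leq t<s}f_t$ is within $(\ln n)^2$ of $t_i$. Hence
\[
H(t_i\mid\hat Y)\leq\ln2+\ln(2(\ln n)^2+1)+o(1)\ln n=o(\ln n).
\]
It follows that
\[
H(\hat Y)=H(\hat Y\mid\mathbf{t})+H(\mathbf{t})-H(\mathbf{t}\mid\hat Y)\geq H(w_N(Y)\mid\mathbf{t})+k\ln n-o(\ln n).
\]
Also $H(\hat Y)\leq H(w_N(Y))+C\ln N$. With (\ref{cheap}) and Lemma~\ref{upper}, we get
\[
NP+k\ln n-o(\ln n)\leq H(\hat Y)+\EE\phi_N(Y)\leq NP+C\ln N.
\]
The last constant does not depend on $k$, so $k>C$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainthm2}]
Assume first that (\ref{noroots}) holds. Two ergodic equilibrium states with entropy greater than $h_*(T)$ are nondegenerate for any common adapted cube, so they are equal by Proposition~\ref{equal}.

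Let $\mu$ be such a state, with entropy $h$, adapted cube $\Omega$ and sets $\mathcal{G}_n$. Following \cite{ledrappier}, let $\lambda$ be the relatively independent self-joining of $\mu$ over its Pinsker factor. Both $\lambda$ and $\mu\times\mu$ have entropy $2h$. They are therefore equilibrium states for $T\times T$ and the potential $\phi(x)+\phi(y)$, whose pressure is $2P$. Almost every ergodic component of either measure is an equilibrium state with both marginals $\mu$, and so has entropy $2h$. The cube $\Omega\times\Omega$ is adapted to all of these components.

We claim that they are nondegenerate, with sets $\mathcal{G}_n\times\mathcal{G}_n$. The first condition of Definition~\ref{nondeg} is clear. Let $F\subset\rr^{2d}$ be a rational invariant subspace not containing $E^c\times E^c$. By symmetry we may assume that $F_1=\{y:(y,0)\in F\}$ does not contain $E^c$. If $(D(\omega),D(\omega'))$ lies in a given coset of $F$, then $\omega'$ determines the coset of $F_1$ containing $D(\omega)$. By Lemma~\ref{coset}, there are at most $e^{n(h+h_*(T))+o(n)}$ such pairs in $\mathcal{G}_n\times\mathcal{G}_n$. Since $h+h_*(T)<2h$, the claim holds.

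The matrix $A\oplus A$ satisfies (\ref{noroots}), so all of these components coincide by Proposition~\ref{equal}. Thus $\lambda=\mu\times\mu$. For a set $E$ in the Pinsker $\sigma$-algebra this gives $\mu(E)=\lambda(E\times E)=\mu(E)^2$. So that $\sigma$-algebra is trivial, which is the K-property.

In general, choose $q$ such that $A^q$ satisfies (\ref{noroots}). Let $\mu$ be an ergodic equilibrium state with $h(\mu)>h_*(T)$. Its $T^q$-ergodic components are equilibrium states for $T^q$ and $\phi_q$, and have entropy $qh(\mu)>qh_*(T)=h_*(T^q)$. We have shown that there is only one such measure and that it has the K-property for $T^q$. So $\mu$ is that measure, and it has the K-property for $T$ as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Under the first hypothesis of (a), every equilibrium state has entropy $P(\phi)-\int\phi\,d\mu>h_*(T)$. Theorem~\ref{mainthm2} and the ergodic decomposition then give uniqueness. The second hypothesis implies the first, because $P(\phi)\geq h(T)+\inf\phi$.

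For (b), let $r$ be the roof function and $s>0$ the entropy of the flow. By Abramov's formula, $P(-sr)=0$, and the measures of maximal entropy of the flow correspond bijectively to the equilibrium states of $-sr$. As $h_*(T)=0$ and $-sr<0$, part (a) applies.
\end{proof}

\section{Nonuniqueness for Dini potentials}\label{dini}

Let $\|x\|$ be the distance from $x\in\TT^d$ to $0$. Put $\psi(x)=(\ln(C_0/\|x\|))^{-3/2}$ and $\psi(0)=0$, with $C_0$ so large that this is a concave increasing function of $\|x\|$. Then $\psi$ has modulus of continuity $O(|\ln r|^{-3/2})$.

\begin{lemma}\label{freeze}
Suppose that the characteristic polynomial of $A$ is irreducible. Then there is $C_6$ such that $h(\nu)\leq C_6\int\psi\,d\nu$ for every invariant measure $\nu$.
\end{lemma}

\begin{proof}
No constant in this proof depends on $\nu$, which we may take to be ergodic. The matrix $A$ is diagonalizable over $\mathbb{C}$, so we may choose the norm to make $R$ an isometry. We use Liouville's inequality in the form
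\begin{equation}\label{liouville}
|v^c|\geq c|v|^{-d}\quad\text{for }v\in\zz^d\setminus\{0\}.
\end{equation}
To see this, take an eigenvalue $\lambda$ of $R$ and pair $v$ with a left $\lambda$-eigenvector of $A$ with entries in $\zz[\lambda]$. The result is an algebraic integer, nonzero by irreducibility. Its modulus is at most $C|v^c|$, its conjugates have modulus at most $C|v|$, and the product of all of these moduli is at least $1$.

Take $\Omega=[-1/2,1/2)^d$. Choose $r_0$ so that $\Omega$ contains the ball of radius $r_0$ about $0$ and its image under $A$. Call a time $t$ \textbf{active} if $\|T^tx\|>r_0$. At inactive times $m_t=0$. The frequency $a$ of active times is at most $C\int\psi\,d\nu$. If $a=0$, then $h(\nu)=0$ by Lemma~\ref{entropy}, so assume $a>0$.

A typical orbit splits into \textbf{gaps} $[s,s+g)$, where $s$ and $s+g$ are consecutive active times. Let $a_g$ be the frequency of gaps of length $g$, so that $\sum a_g=a$ and $\sum ga_g=1$. The digit sequence is determined by the gaps and by one digit for each gap. Comparing the distribution $a_g/a$ with $6/(\pi^2g^2)$, we get
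\begin{equation}\label{gapentropy}
h(\nu)\leq Ca+\sum_ga_g\ln(a/a_g)\leq Ca+2\sum_ga_g\ln g.
\end{equation}

For a gap $[s,s+g)$, the value of $|z_t|$ is constant on $s<t\leq s+g$. Call the gap \textbf{deep} if this value is at most $\exp(-g^{3/5})$, and \textbf{shallow} otherwise. Let $N(u)$ and $N'(u)$ be the frequencies of deep and of shallow gaps of length at least $e^u$. Put $I=\int_0^\infty N(u)\,du$ and $I'=\int_0^\infty N'(u)\,du$. Then $I+I'=\sum a_g\ln g\leq1$. The sum of $\psi$ along a shallow gap is at least $c(g-1)g^{-9/10}\geq c\ln g$. Hence $I'\leq C\int\psi\,d\nu$.

To bound $I$, consider two deep gaps of length at least $g$, where $g$ is large. Let the first end at $s$ and the second begin at $s'\geq s$. Then
\[
x_{s'+1}=A^{s'+1-s}x_s+v,\qquad v\in\zz^d,\quad|v|\leq C^{s'+1-s},\quad|v^c|\leq2\exp(-g^{3/5}).
\]
The first gap shows that the stable component of $x_s$ is at most $C\theta^g$, and that its center component is at most $\exp(-g^{3/5})$. If $v$ were $0$, the second gap would bound the unstable component by $C\theta^g$. This is impossible, because $s$ is active. So (\ref{liouville}) applies, and gives $s'-s\geq cg^{3/5}$.

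For large $u$, the stretch between consecutive deep gaps of length at least $e^u$ therefore contains either a gap of length at least $e^{0.55u}$, or at least $ce^{0.05u}$ gaps. Counting these stretches gives
\[
N(u)\leq\big(N(0.55u)-N(u)\big)+N'(0.55u)+Cae^{-0.05u}.
\]
Since $N(u)\leq a$, this holds for all $u\geq0$ once $C$ is increased. Integrating, we get $(2-1/0.55)I\leq I'/0.55+Ca$. The coefficient on the left is positive, so $I\leq C\int\psi\,d\nu$. The lemma now follows from (\ref{gapentropy}).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainex}]
Suppose first that the characteristic polynomial is irreducible, and put $\phi(x)=-C_6\psi(2x)$. The map $x\mapsto2x$ is finite-to-one and commutes with $T$, so it preserves the entropy of invariant measures. By Lemma~\ref{freeze}, $h(\nu)+\int\phi\,d\nu\leq0$ for every invariant $\nu$. Equality holds for the measures on periodic orbits in the finite invariant set $\{x:2x=0\}$, and there are at least two such orbits.

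In general, choose an irreducible factor of the characteristic polynomial which has a root of modulus one. There is an invariant subtorus $Y$ such that the automorphism induced on $\TT^d/Y$ has this factor as its characteristic polynomial. Pull back the potential just constructed from $\TT^d/Y$. By the relative variational principle (\cite{LW}), the entropy of an invariant measure exceeds that of its projection by at most $h(T|_Y)$. Haar measure on the preimage of a periodic orbit attains this bound. So the two periodic orbits give two equilibrium states with disjoint supports.

For the last statement, Bowen's theorem (\cite{bowen}) applies to Dini potentials on hyperbolic automorphisms. We have just treated the automorphisms which are ergodic and not hyperbolic. If $T$ is not ergodic, then Haar measure is a non-ergodic measure of maximal entropy, and so uniqueness already fails for the zero potential.
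\end{proof}

\begin{thebibliography}{99}

\bibitem{baker} A. Baker, \emph{Transcendental number theory}, Cambridge University Press, 1975.

\bibitem{berg} K. Berg, Convolution of invariant measures, maximal entropy, \emph{Math. Systems Theory} 3 (1969), 146--150.

\bibitem{bowen2} R. Bowen, Entropy-expansive maps, \emph{Trans. Amer. Math. Soc.} 164 (1972), 323--331.

\bibitem{bowen} R. Bowen, Some systems with unique equilibrium states, \emph{Math. Systems Theory} 8 (1974/75), 193--202.

\bibitem{CRH} P. D. Carrasco and F. Rodriguez-Hertz, Equilibrium states for center isometries, arXiv:2103.07323.

\bibitem{CPZ} V. Climenhaga, Ya. Pesin and A. Zelerowicz, Equilibrium measures for some partially hyperbolic systems, \emph{J. Mod. Dyn.} 16 (2020), 155--205.

\bibitem{CT} V. Climenhaga and D. J. Thompson, Unique equilibrium states for flows and homeomorphisms with non-uniform structure, \emph{Adv. Math.} 303 (2016), 745--799.

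\bibitem{hofbauer} F. Hofbauer, Examples for the nonuniqueness of the equilibrium state, \emph{Trans. Amer. Math. Soc.} 228 (1977), 223--241.

\bibitem{KS} A. Katok and R. J. Spatzier, Invariant measures for higher-rank hyperbolic abelian actions, \emph{Ergodic Theory Dynam. Systems} 16 (1996), 751--778.

\bibitem{KOR} D. Kwietniak, P. Oprocha and M. Rams, On entropy of dynamical systems with almost specification, \emph{Israel J. Math.} 213 (2016), 475--503.

\bibitem{ledrappier} F. Ledrappier, Mesures d'\'equilibre d'entropie compl\`etement positive, \emph{Ast\'erisque} 50 (1977), 251--272.

\bibitem{LW} F. Ledrappier and P. Walters, A relativised variational principle for continuous transformations, \emph{J. London Math. Soc.} (2) 16 (1977), 568--576.

\bibitem{lind} D. Lind, Dynamical properties of quasihyperbolic toral automorphisms, \emph{Ergodic Theory Dynam. Systems} 2 (1982), 49--68.

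\bibitem{LS} E. Lindenstrauss and K. Schmidt, Symbolic representations of nonexpansive group automorphisms, \emph{Israel J. Math.} 149 (2005), 227--266.

\bibitem{marcus} B. Marcus, A note on periodic points for ergodic toral automorphisms, \emph{Monatsh. Math.} 89 (1980), 121--129.

\bibitem{pavlov} R. Pavlov, On intrinsic ergodicity and weakenings of the specification property, \emph{Adv. Math.} 295 (2016), 250--270.

\bibitem{pavlov2} R. Pavlov, On non-uniform specification and uniqueness of the equilibrium state in expansive systems, \emph{Nonlinearity} 32 (2019), 2441--2466.

\bibitem{SV} R. Spatzier and D. Visscher, Equilibrium measures for certain isometric extensions of Anosov systems, \emph{Ergodic Theory Dynam. Systems} 38 (2018), 1154--1167.

\bibitem{szemeredi} E. Szemer\'edi, On sets of integers containing no four elements in arithmetic progression, \emph{Acta Math. Acad. Sci. Hungar.} 20 (1969), 89--104.

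\bibitem{walters} P. Walters, \emph{An introduction to ergodic theory}, Springer, 1982.

\bibitem{WW} T. Wang and W. Wu, Thermodynamic formalism for non-uniform systems with controlled specification and entropy expansiveness, arXiv:2504.12706.

\end{thebibliography}

\end{document}
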